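\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathcal C}\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}\newcommand{\bH}{\mathbf H}\newcommand{\bB}{\mathbf B}
\newcommand{\fb}{\mathfrak b}\newcommand{\fe}{\mathfrak e}\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\EL}{EL}\DeclareMathOperator{\tr}{tr}
\title{Tangent flows with transversal crossings in mean curvature flow:\\
uniqueness, and exclusion for embedded flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
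\maketitle
\begin{abstract}
We prove, in every dimension, that a pair of crossing hyperplanes is never a
tangent flow of a smooth embedded mean curvature flow. The same holds for every
closed self-shrinker whose self-intersection set is nonempty and consists of
transversal double points. These are cases of Ilmanen's conjecture on the
singular set of tangent flows, and we assume no convexity, genericity or
integrability. More generally, a cyclic unit-regular Brakke flow with such a
tangent flow has no other tangent flow at that point, and is smoothly immersed in
a backward neighborhood of it. The main tool is a parabolic Harnack inequality
for the distance from a Brakke flow to the set of smooth immersed flows.
\end{abstract}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}
\subsection{Main theorem}
Let $M_t^m\subset\R^{m+1}$, $t<T$, move by mean curvature. By Huisken's
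monotonicity formula \cite{Huisken,Ilmanen}, its parabolic blowups at a point
$(z_0,T)$ subconverge to \emph{tangent flows} $\sqrt{-t}\,\Sigma$, $t<0$, where
$\Sigma$ is an integral varifold with
\begin{equation}\label{eq:shrinker}
\bH+\tfrac12z^\perp=0 .
\end{equation}
One wants to know which singular $\Sigma$ can occur, and whether $\Sigma$ depends
on the subsequence.

Uniqueness is known, with multiplicity one, for closed embedded shrinkers
\cite{Schulze}, round cylinders \cite{CM} and asymptotically conical shrinkers
\cite{CS}. For the first singular time of embedded surfaces in $\R^3$, see
\cite{OpenAI}. Fang--Han \cite{FH1,FH2} recently treated singular models: strictly
stable minimal cones with smooth links, and cylinders over them, under
nonresonance and rigidity hypotheses.

Concerning the first question, Ilmanen conjectured that for a smooth embedded flow
the singular set of $\Sigma$ has dimension at most $m-3$; see \cite{Ilmanen} and
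the introduction of \cite{CMgeneric}. For $m=2$ he proved that the support of
$\Sigma$ is smooth and embedded, using the Gauss--Bonnet theorem, and
Bamler--Kleiner \cite{BK} proved that the multiplicity is one. In higher
dimensions, regularity is known under further assumptions, such as mean convexity
\cite{WhiteMC} or a bound on the total curvature \cite{HW}.

The simplest singularity forbidden by the conjecture is a transversal crossing of
two sheets. Compactness arguments do not exclude it, because embedded solutions do
converge to crossings. The blowdown of Scherk's singly periodic surface is a pair
of planes, and M\o ller \cite{Moller} constructed embedded shrinkers converging to
the union of a sphere and a torus. In these examples the crossing is replaced by a
row of small necks. For $m\ge3$ no bound on the number of necks along a flow is
known, and the issue is whether the necks can become infinitely fine in finite
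time.

The same examples limit the existing regularity theory. Simon's excess decay near
cylindrical cones \cite{SimonCyl} needs points of high density all along the
spine. Later results exclude necks by stability \cite{Wic} or by a topological
condition in the density gaps \cite{BMW}. The parabolic results
\cite{TW,SW,ST} concern triple junctions, which cannot be smoothed. We make no
assumption on the necks.

\paragraph{Main result.}
Let $m\ge2$. A \emph{crossing hypersurface} is a smooth properly immersed
hypersurface whose self-intersections are all transversal double points. We give
each sheet multiplicity one. We consider shrinkers $\Sigma$ of two types.
\begin{itemize}
\item[(F)] $\Sigma=\C$ is the union of two distinct hyperplanes $P_1,P_2$ through
the origin.
\item[(C)] $\Sigma$ is a closed crossing hypersurface satisfying
\eqref{eq:shrinker}. It need not be connected or orientable.
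\end{itemize}
An integral Brakke flow is \emph{cyclic} if almost all of its slices have zero
boundary mod~$2$ \cite{WhiteMod2}. It is \emph{unit-regular} if it is smooth near
every point of Gaussian density one. Smooth flows, and the flows obtained from
them by elliptic regularization, have both properties.

\begin{thm}[Uniqueness and regularity]\label{thm:main}
Let $(\mu_t)_{t<T}$ be a cyclic unit-regular integral Brakke flow in $\R^{m+1}$
with
\begin{equation}\label{eq:area}
\mu_t(B_R(z))\le\Lambda R^m\qquad\text{for all }t,\ z,\ R .
\end{equation}
Suppose that one tangent flow at $(z_0,T)$ is $\sqrt{-t}\,\Sigma$, with $\Sigma$
of type \textup{(F)} or \textup{(C)}. Then it is the only tangent flow there.
Moreover, near $z_0$ and for $t<T$ close to $T$:
\begin{itemize}
\item in case \textup{(F)}, the flow is the sum of two smooth embedded flows,
which extend smoothly to time $T$ and are tangent to $P_1$ and $P_2$ at
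$(z_0,T)$;
\item in case \textup{(C)}, the flow is smoothly immersed, and its rescaled slices
are normal graphs over $\Sigma$ which converge smoothly to $\Sigma$.
\end{itemize}
\end{thm}

Transversal double points persist under small perturbations. Hence we obtain the
following cases of Ilmanen's conjecture.

\begin{cor}\label{cor:embedded}
Let $M_t$, $t<T$, be a smooth properly embedded mean curvature flow in $\R^{m+1}$
satisfying \eqref{eq:area}, for instance a closed one. Then no tangent flow is a
pair of crossing hyperplanes, and every tangent flow of type \textup{(C)} is
embedded.
\end{cor}

We do not treat higher multiplicity, tangential or triple intersections, or
noncompact shrinkers other than (F). In particular the full conjecture remains
open.

Both cases rest on a local estimate. Put $k=m-1$ and choose orthonormal
coordinates $(x_1,x_2,y)\in\R^2\times\R^k$ in which $P_i=\{x_2=\ell_i(x_1)\}$ with
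$\ell_1=-\ell_2$. We identify a flow with the measure $V=V_t\dd t$ on triples
$(z,S,t)$, where $S$ is the tangent hyperplane. For an open subset $O$ of
spacetime, set
\[
\|V-V'\|_O:=\sup\{|V(f)-V'(f)|:\ \|f\|_{C^{10}}\le1,\ f\text{ compactly supported
over }O\}.
\]
A \emph{cylinder} is a set $Q_r=B_r\times(-r^2,r^2)$, or a translate, in the
variables $(x_1,y,t)$ or $Y=(y,t)$. Fix $\delta_0>0$ small compared with
$|\nabla\ell_1|$. We define the \textbf{neck excess} of a flow over the unit
cylinder by
\[
\fe(Q_1):=\inf_g\|V-V_g\|_{Q_1\times\R}.
\]
Here $V_g$ is the sum of two smooth graphical flows $x_2=g_i(x_1,y,t)$ over $Q_1$
with $|\nabla g_i-\nabla\ell_i|\le\delta_0$. For other cylinders $\fe$ is defined
by translation and parabolic scaling. It vanishes exactly when the flow is such a
sum.

\begin{thm}[Harnack inequality]\label{thm:harnack}
For every cylinder $Q\subset\{t<0\}$ there are $\epsilon>0$ and $C<\infty$,
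depending only on $Q$, $\C$ and $\Lambda$, with the following property. Let $V$ be
a cyclic integral Brakke flow in
$O=(B^m_{1/\epsilon}\times\R)\times(-1/\epsilon,5)$ satisfying \eqref{eq:area} and
$\|V-V_\C\|_O\le\epsilon$. Then
\[
\fe(Q)\le C\,\fe(Q_2).
\]
\end{thm}

There is no additive error term. The estimate contains a strong maximum principle:
if the flow is immersed near one point of the crossing, then it was immersed at
earlier times. Our estimates also apply to self-similar flows.

\begin{cor}\label{cor:rigid}
Let $\Sigma$ be of type \textup{(F)} or \textup{(C)} and have a double point. If
connected, smooth, properly embedded shrinkers with uniformly bounded area ratios
converge to $\Sigma$ as varifolds, then eventually their Gaussian area is strictly
less than that of $\Sigma$.
\end{cor}

\subsection{Strategy and organization}
Necks lower the area, so removing them costs energy, which a gradient flow cannot
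supply. The difficulty is that this energy may be far smaller than the effect of
the curvature of the sheets. We therefore compare the flow with exact immersed
solutions.

\paragraph{(A) Necks are detected by tilt along the crossing.}
A cyclic stationary network asymptotic to two crossing lines is a pair of lines.
Hence a neck must either tilt in a direction along the crossing or move. A
stopping time argument and Hardy's inequality make this quantitative
(Lemma~\ref{lem:neck}).

\paragraph{(B) The choice of the reference flow.}
The height over an immersed solution solves the linearized equation across the
crossing, up to an error bounded by the quadratic excess. We can therefore choose
the reference flow so that the \emph{unsquared} weak distance is bounded by the
quadratic excess (Proposition~\ref{prop:improve}).

\paragraph{(C) The defect measure.}
After normalization, the tilt along the crossing converges to a measure $\fb$ on
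the crossing. A Pohozaev identity shows that the defect of area is $-\fb$. Because
of this sign, Brakke's inequality makes $\fb$ a supersolution of a parabolic
inequality. An iteration transfers the Harnack inequality for $\fb$ to the flow.

\paragraph{(D) Necks cannot decay.}
In case (F), the Gaussian area excess decays exponentially in rescaled time and
dominates the neck excess, while (C) forbids exponential decay of a nonzero neck
excess. In case (C), convergence may be slow. There we show that the area deficit
of the necks is nondecreasing up to summable relative errors.

\medskip
Several ingredients come from earlier work. The Gaussian vector fields and the
truncated distance in Lemma~\ref{lem:gauss} are adapted from \cite{FH1,FH2}, and
the use of tilt along the spine goes back to \cite{SimonCyl}. Testing Brakke's
inequality against the velocity of a smooth solution is the relative entropy
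method; see \cite{FHLS}. Defect measures were used in a similar spirit by Lin
\cite{Lin}.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains (A) and (B). Section~\ref{sec:harnack} proves
Theorem~\ref{thm:harnack}. Section~\ref{sec:main} proves Theorem~\ref{thm:main}
and Corollary~\ref{cor:rigid}. Section~\ref{sec:examples} gives examples.

\section{Preliminary estimates}\label{sec:prelim}
From now on a \emph{flow} is a cyclic integral Brakke flow satisfying
\eqref{eq:area}. This class is closed under limits \cite{IlmanenER,WhiteMod2}, the
mean curvature is perpendicular to $S$, and supports converge by the clearing-out
lemma \cite{Brakke}. By \emph{Brakke's theorem} we mean the following statement
\cite{Brakke,KT}: flows which converge on an open subset of spacetime to a smooth
embedded flow of multiplicity one are eventually smooth, and converge smoothly, on
compact subsets.

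We identify a hyperplane $S$ with the orthogonal projection onto it. Distances in
spacetime are parabolic. By \emph{interior estimates} we mean that a solution of a
linear parabolic equation with uniformly smooth coefficients is bounded locally in
every $C^l$ by its norm in any fixed space $(C^{l'})^*$.

\subsection{Brakke's inequality relative to a smooth flow}
By Brakke's inequality,
\[
\mathcal M(\phi):=\int(\phi_t+\bH\cdot\nabla\phi-\phi|\bH|^2)\dd V
\]
defines a nonnegative Radon measure. For a smooth vector field $W(z,t)$ put
\[
\Psi:=\bH-S^\perp W,\qquad \D_W:=\mathcal M+|\Psi|^2V .
\]
Use $|\bH|^2=|\Psi|^2+\Psi\cdot W+\bH\cdot W$ and the first variation formula. For
compactly supported $X$ and $\phi$ we get
\begin{align}
\int\Psi\cdot X\dd V&=-V(p_X),\qquad p_X:=\dv_SX+S^\perp W\cdot X,\label{eq:p}\\
\D_W(\phi)&=\int\bigl(\phi_t+W\cdot\nabla\phi+\phi\dv_SW
+\Psi\cdot(\nabla\phi-\phi W)\bigr)\dd V,\label{eq:D1}\\
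\D_W(\phi)&=V(f_{\phi,W}),\qquad
f_{\phi,W}:=\phi_t+\dv_S(2\phi W-\nabla\phi)+\phi|S^\perp W|^2.\label{eq:D2}
\end{align}
Identity \eqref{eq:D1} only requires $\phi\in C^1$.

A \emph{model} $\Gamma$ is a smooth mean curvature flow of crossing hypersurfaces.
Its \emph{wall} is its set of double points. Near a point of the wall, let
$d_1,d_2$ be the signed distances to the two sheets, and let $\Pi$ be the
projection onto $\{\nabla d_1,\nabla d_2\}^\perp$. We set
\[
b(z,S,t):=\tr(\Pi S^\perp\Pi),
\]
cut off away from the wall. Let $X_0$ be the vector field with $\Pi X_0=0$ and
$X_0\cdot\nabla d_i=d_i$. It is tangent to both sheets. On the wall we have
$X_0=0$ and $\nabla X_0=I-\Pi$, so that
\begin{equation}\label{eq:poho}
\dv_SX_0=1+b\quad\text{on the wall, for every }S .
\end{equation}

By transversality, every smooth normal field on $\Gamma$ is the normal part of a
smooth ambient field. In particular there is a \emph{velocity field} $W$, whose
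normal part on each sheet is the mean curvature. Also, the Gauss lift
$\{(z,T_z\Gamma_t,t)\}$ is embedded. Let $\omega(z,S,t)$ be a smooth function
which equals the squared distance to the lift near it and is comparable to one
elsewhere. The \emph{quadratic excess} is
\[
\X(\Gamma;K):=\int_K\omega\dd V+\D_W(K).
\]
We have $b\le C\omega$, and changing $W$ changes $\X$ by a bounded factor. Both
$\omega$ and $f_{\phi,W}$ have integral zero over $\Gamma$. Hence
\begin{equation}\label{eq:Xweak}
\X(\Gamma;K)\le C\|V-V_\Gamma\|_O\qquad(K\Subset O).
\end{equation}

In the rest of this section and in Subsection~\ref{sec:defect}, $\Gamma$ is the
static flow $\C$ or the flow $\sqrt{-t}\,\Sigma$ of type (C). We consider flows
$V^j\to V_\Gamma$ and models $\Gamma^j\to\Gamma$ in an open set $O$. The models
and their velocity fields converge smoothly. The symbols $b$, $\omega$, $\Psi$,
$\X$ refer to $V^j$ and $\Gamma^j$. Estimates hold for large $j$, with constants
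depending only on $\Gamma$, $\Lambda$ and the sets involved. Arguing by
contradiction, we obtain the same estimates for all flows sufficiently close to
$\Gamma$, and we use this without comment.

\subsection{The neck estimate}
\begin{lem}\label{lem:neck}
Let $K\Subset K'\Subset O$. There are normal fields $u=u^j$ on $\Gamma^j$,
uniformly Lipschitz in space and tending to zero uniformly, whose graphs $V_u$
agree with $V^j$ in $K$ outside neighborhoods shrinking to the wall. For every
small $\sigma>0$ and all large $j$,
\begin{equation}\label{eq:neck}
|V^j-V_u|(K)+\int_K|\nabla u|^2\le C\int_{K'}\bigl(b+\sigma^2|\Psi|^2
+\sigma^2\omega+\mathbf 1_{\{\dist(\cdot,\,\mathrm{wall})>\sigma\}}\,\omega\bigr)\dd V^j,
\end{equation}
with $C$ independent of $\sigma$. If each $\Gamma^j$ is a static pair of
hyperplanes and $W=0$, the term $\sigma^2\omega$ can be omitted.
\end{lem}
\begin{proof}
Let $\mathcal R$ denote the integral on the right. It suffices to construct $u$
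locally. Indeed, two local solutions agree outside a set of measure $C\mathcal R$,
so they can be joined by a partition of unity. Away from the wall we use Brakke's
theorem.

Near a point of the wall, complete $\xi=(d_1,d_2)$ to a coordinate system by $k$
linear functions $y$, and write $Y=(y,t)$. A graph $\xi_2=u(\xi_1,Y)$ with small
gradient moves by mean curvature if and only if
\begin{equation}\label{eq:graph}
u_t=A^{pq}(\xi_1,Y,u,\nabla u)\,u_{pq}+A^0(\xi_1,Y,u,\nabla u).
\end{equation}
The coefficients are uniformly smooth and parabolic, and $A^0(\cdot,0,0)=0$. On
such a graph
\[
b\asymp|\nabla_yu|^2,\qquad\omega\asymp u^2+|\nabla u|^2,\qquad
u_t^2\le C(|\Psi|^2+\omega).
\]
The same holds with $\xi_1$ and $\xi_2$ exchanged. For static hyperplanes,
$A^{pq}$ depends only on $\nabla u$, $A^0=0$, and $|u_t|\le C|\Psi|$.

\emph{Step 1: stopping time.}
Fix small $\delta,r_*>0$. Call $(\xi,Y,r)$ \emph{good} if, in
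\[
\{r/10<|\xi'-\xi|<10r\}\times Q_{10r}(Y),
\]
the flow consists of four smooth graphs of multiplicity one, one over each
coordinate half-axis issuing from $\xi$, whose heights $v$ over these half-axes
satisfy $r^{-1}|v|+|\nabla v|+r|\nabla^2v|<\delta$.

For each $Y$ we build, measurably in $Y$, a chain of good triples
$(\xi^l,Y,2^{-l}r_*)$ with $|\xi^{l+1}-\xi^l|\le10\delta2^{-l}r_*$. We take
$\xi^l=0$ as long as possible, and then continue until the chain cannot be
prolonged. Let $w(Y)\ge0$ and $\xi(Y)$ be its last, or limiting, radius and
center. By Brakke's theorem $w\to0$ and $\xi\to0$ uniformly as $j\to\infty$.

Outside the disc of radius $w(Y)$ about $\xi(Y)$, the slice of the flow over $Y$
consists of four curves. We call their union over all $Y$ the \emph{good part}.
The chains of $Y$ and $Y'$ describe the same four curves over $Y'$ at all scales
larger than $\dist(Y,Y')+w(Y)+w(Y')$, by induction from the top scale. Therefore
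\begin{equation}\label{eq:centers}
|\xi(Y)-\xi(Y')|\le C\delta\bigl(\dist(Y,Y')+w(Y)+w(Y')\bigr).
\end{equation}

At each time the good part is the union of two $C\delta$-Lipschitz graphs over
subsets of the two sheets. To see this, take two good points over one sheet, and
let $r$ be the larger of their distances to their centers. If their base points
are within $r/100$, they lie on one graph of one good triple. Otherwise
\eqref{eq:centers} bounds the difference of their heights by $C\delta r$. Let $u$
be a $C\delta$-Lipschitz extension with the same supremum. Since $\delta$ is
small, its graph is also a normal graph over $\Gamma^j$, with comparable gradient.

\emph{Step 2: the cost of stopping.}
Let $r=w(Y)>0$. Put $P=\{|\xi-\xi(Y)|<10r\}\times Q_{10r}(Y)$, and let $A$ be the
part of the flow in $\{r<|\xi-\xi(Y)|<2r\}\times Q_r(Y)$. We claim that
\begin{equation}\label{eq:stop}
r^{m+2}\le C\int_P(b+r^2|\Psi|^2)\dd V^j+C\int_A|\nabla v|^2 .
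\end{equation}
If not, rescale a sequence of counterexamples to unit size. Since $r\to0$, the
coordinates become linear and $W$ tends to zero. The limit flow has $\bH=0$ and
$b=0$. So almost every slice is the product of $\R^k$ with a cyclic stationary
integral $1$-varifold $\gamma$ in a disc. In the annulus, $\gamma$ consists of
four segments. They are independent of time, and they are parallel to the axes
because $\nabla v=0$ on $A$.

Prolong the segments to rays. Then $\gamma$ is stationary in $\R^2$ and has
density two at infinity. Suppose its density is less than two everywhere. Points
of density $3/2$ are excluded mod~$2$, so $\gamma$ is a disjoint union of lines.
This is impossible, since its rays are not all parallel. Hence $\gamma$ has a
point $\xi'$ of density two, and by monotonicity it is the pair of coordinate
lines through $\xi'$. We have $|\xi'|\le2\delta$. By Brakke's theorem the triple
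with center $\xi'$ and radius $1/2$ is eventually good. It prolongs the chain,
which is a contradiction.

\emph{Step 3: Hardy's inequality.}
For a point $p$ of the flow, let $\mathsf r(p)$ be the supremum of the radii
$r\le\sigma$ such that, in the parabolic ball of radius $r$ about $p$, the flow is
one smooth graph $v$ with $|\nabla v|\le\delta$ and $r|\nabla^2v|\le1$. The
function $\mathsf r$ is $1$-Lipschitz. Differentiate \eqref{eq:graph} and apply
Caccioppoli's inequality, first to $\nabla v$ and then to $\nabla_yv$. On nested
cylinders of radius comparable to $\mathsf r(p)$, this gives the $L^2$ bounds
\[
\mathsf r\|\nabla^2v\|\le C\|\omega^{1/2}\|,\qquad
\mathsf r\|\nabla\nabla_yv\|\le C\|\nabla_yv\|
+C\mathsf r^2\bigl(\|\nabla^2v\|+\|\omega^{1/2}\|\bigr).
\]
The last term is absent for static hyperplanes. The remaining second derivative of
$v$ is given by \eqref{eq:graph}. Summing over a Whitney cover, we get
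\begin{equation}\label{eq:hess}
\int\mathsf r^2|\nabla^2v|^2\le C\mathcal R .
\end{equation}

Parametrize one of the four curves of a chain by the coordinate $s\ge s_0$ along
its half-axis, where $|s_0|\ll\sigma$. Choose $\sigma'\asymp\sigma$ so that the
part $s\ge\sigma'$ has distance more than $\sigma$ from the wall. We have
$\mathsf r\ge c(s-s_0)$ for $s\le2\sigma'$. By Hardy's inequality,
\[
\int_{s_0}^{\sigma'}v_s^2\le C\int_{s_0}^{2\sigma'}(s-s_0)^2v_{ss}^2
+C\int_{\sigma'}^{2\sigma'}v_s^2 .
\]
Integrate in $Y$ and use \eqref{eq:hess}. Thus the integral of $|\nabla v|^2$ over
the good part is at most $C\mathcal R$.

\emph{Step 4: covering.}
By Vitali's argument there are points $Y_\alpha$, with $r_\alpha=w(Y_\alpha)>0$,
such that the cylinders $Q_{10r_\alpha}(Y_\alpha)$ are disjoint and each $Y$ with
$w(Y)>0$ lies in some $Q_{30r_\alpha}(Y_\alpha)$ with $r_\alpha\ge w(Y)$. By
\eqref{eq:centers}, the centers over $\{w=0\}$ form at each time a Lipschitz graph
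of dimension $k$, which has no mass. By \eqref{eq:centers} and \eqref{eq:area},
\[
|V^j-V_u|(K)\le C\sum_\alpha r_\alpha^{m+2}.
\]
Apply Step~3 over each $Q_{r_\alpha}(Y_\alpha)$ to the curves of the chain of
$Y_\alpha$. This gives $\sum_\alpha\int_{A_\alpha}|\nabla v|^2\le C\mathcal R$.
Then \eqref{eq:stop} gives $\sum r_\alpha^{m+2}\le C\mathcal R$, and
\eqref{eq:neck} follows.
\end{proof}

\subsection{The linearized equation and the choice of the model}
For a smooth function $f(z,S,t)$, let $\EL_j[f]$ be the Euler--Lagrange expression
of $\int f$ on $\Gamma^j$ under normal variations. Let $\EL[f]$ be the same
expression on $\Gamma$. We write $\mathcal P_j=\Delta+|A|^2-\partial_t$ for the
linearized flow operator on $\Gamma^j$.

\begin{lem}\label{lem:linear}
Suppose $\X(\Gamma^j;O)\le\eps_j$. For $f$ and normal fields $\zeta$ supported in
a fixed compact subset of $O$, we have
\begin{align}
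V^j(f)-V_{\Gamma^j}(f)&=\int_{\Gamma^j}u\cdot\EL_j[f]+O(\eps_j\|f\|_{C^2}),
\label{eq:expand}\\
\int_{\Gamma^j}u\cdot\mathcal P_j^*\zeta&=O(\eps_j\|\zeta\|_{C^4}).\label{eq:weak}
\end{align}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:neck}, the mass of $V^j-V_u$ and the integral of
$u^2+|\nabla u|^2$ are locally $O(\eps_j)$. Taylor's formula and integration by
parts give \eqref{eq:expand}.

For \eqref{eq:weak} we may assume that $\zeta$ is supported near a point of the
wall, since elsewhere $V^j$ is a smooth graphical flow. Choose an ambient field
$X$ with normal part $\zeta$ on both sheets, and put
\[
\phi_0:=X\cdot X_0,\qquad
\zeta_i:=(X-\nabla\phi_0+\phi_0W)\cdot\nabla d_i,\qquad
\phi_i:=\phi_0+\zeta_id_i .
\]
On the $i$th sheet, $\nabla\phi_i-\phi_iW$ has normal part $\zeta$. The functions
$\zeta_i$ vanish on the wall, so $\phi_1-\phi_2$ vanishes there to second order.
Hence
\[
\phi:=\frac{d_2^2\phi_1+d_1^2\phi_2}{d_1^2+d_2^2}
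\]
is of class $C^{1,1}$. The field $\partial_t+W\cdot\nabla$ is tangent to both
sheets in spacetime, so
\[
|\phi-\phi_i|+|(\partial_t+W\cdot\nabla)(\phi-\phi_i)|\le Cd_i^2,\qquad
|\nabla(\phi-\phi_i)|\le C|d_i| .
\]

Let $\chi_1(S)+\chi_2(S)=1$ be a partition of unity with $\chi_i=1$ near the
tangent planes of the $i$th sheet. On the support of $\chi_i$ we have
$d_i^2\le C\omega$. It follows that
$|S^\perp(\nabla\phi-\phi W-X)|^2\le C\omega$. Now \eqref{eq:p} and \eqref{eq:D1}
give $V^j(f)=O(\eps_j\|\zeta\|_{C^4})$ for the smooth function
\[
f:=\sum_i\chi_i\,(\partial_t\phi_i+W\cdot\nabla\phi_i+\phi_i\dv_SW)-p_X .
\]
On any smooth family of hypersurfaces close to the $i$th sheet, with normal
velocity $\mathbf v$, integration by parts gives
\[
\iint f=\iint(W^\perp-\mathbf v)\cdot(\nabla\phi_i-\phi_i\bH-X)^\perp
+(\bH-\mathbf v)\cdot X .
\]
Both factors of the first product vanish on the sheet. Hence $V_{\Gamma^j}(f)=0$
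and $\EL_j[f]=\mathcal P_j^*\zeta$. So \eqref{eq:weak} follows from
\eqref{eq:expand}.
\end{proof}

\begin{prop}\label{prop:improve}
Let a compact set $K$ be covered by finitely many open sets $O_\alpha$. Suppose
there are models $\Gamma^j_\alpha\to\Gamma$ in $O_\alpha$ with
$\X(\Gamma^j_\alpha;O_\alpha)\le\eps_j\to0$. Then there are models
$\Gamma^j\to\Gamma$ in a neighborhood $O'$ of $K$ with
\begin{equation}\label{eq:adapted}
\|V^j-V_{\Gamma^j}\|_{O'}\le C\eps_j .
\end{equation}
For any models satisfying \eqref{eq:adapted}, the heights $u^j$ are locally
$O(\eps_j)$ in $(C^{10})^*$. Two such sequences of models differ by $O(\eps_j)$ in
$C^\infty_{\rm loc}$.
\end{prop}
\begin{proof}
We write models as normal graphs $h$ over $\Gamma$, and the flow equation as
$\mathcal N(h)=0$. Approximate solutions can be corrected as follows. Suppose
$h_j\to0$ and $\mathcal N(h_j)=O(\eta_j)$ in $C^\infty_{\rm loc}$. Take cutoffs
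with $\chi=1$ on the support of $\chi'$. By Schauder theory for the Cauchy problem
on $\Gamma$ and the inverse function theorem, we can solve
$\mathcal N(h_j')=(1-\chi')\mathcal N(\chi h_j)$ with zero initial data. Where
$\chi'=1$, this gives an exact solution $h_j'=h_j+O(\eta_j)$.

By Lemma~\ref{lem:neck}, the heights of the models $\Gamma^j_\alpha$ differ on
overlaps by $O(\eps_j^{1/2})$ in $L^2_{\rm loc}$, hence in $C^\infty_{\rm loc}$.
Join them by a partition of unity and correct the result. We obtain one model
$\hat\Gamma^j$ near $K$ with quadratic excess $O(\eps_j)$. Let $u$ be the height
over it.

Extend the coefficients of $\mathcal P_j$ to all of $\Gamma$, and solve
$\mathcal P_ju'=\chi\mathcal P_ju$ with zero initial data. By \eqref{eq:weak},
duality and Schauder estimates, $u'=O(\eps_j)$ in $(C^8)^*$. Where $\chi=1$, the
difference $u^0=u-u'$ solves $\mathcal P_ju^0=0$. By interior estimates it is
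$O(\eps_j^{1/2})$ in $C^\infty_{\rm loc}$. Its graph therefore solves the flow
equation up to $O(\eps_j)$. Let $\Gamma^j$ be the corrected solution. Both
$V^j(f)$ and $V_{\Gamma^j}(f)$ equal
\[
V_{\hat\Gamma^j}(f)+\int u^0\cdot\EL_j[f]+O(\eps_j\|f\|_{C^{10}}),
\]
which proves \eqref{eq:adapted}.

Every normal field $\zeta\nabla d_i$ on the $i$th sheet equals
$\EL_j[\chi_i\zeta d_i]$. So \eqref{eq:adapted}, \eqref{eq:Xweak} and
\eqref{eq:expand} give the bound on $u^j$. In the same way, the height of one
model over another is $O(\eps_j)$ in $(C^{10})^*$. It solves a linear parabolic
equation, so interior estimates give the last assertion.
\end{proof}

\section{Compactness and the Harnack inequality}\label{sec:harnack}
\subsection{The defect measure}\label{sec:defect}
Suppose $\|V^j-V_{\Gamma^j}\|_O=O(\eps_j)$, where $0<\eps_j\to0$. After passing to
a subsequence, the limits
\[
\mathcal L(f):=\lim\eps_j^{-1}\bigl(V^j-V_{\Gamma^j}\bigr)(f),\qquad
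\bB:=\lim\eps_j^{-1}\,\Pi S^\perp\Pi\,V^j,\qquad\fb:=\tr\bB
\]
exist. The first is unchanged if $f$ is replaced by a sequence converging smoothly
to $f$. The second is a measure on spacetime with values in nonnegative symmetric
matrices. By Proposition~\ref{prop:improve}, $\bB$ does not depend on the choice
of the models.

\begin{prop}\label{prop:defect}
The measure $\bB$ is supported on the wall. On compact sets disjoint from the wall
$\X=o(\eps_j)$, and for $K\Subset K'\Subset O$,
\begin{equation}\label{eq:omega}
\limsup\eps_j^{-1}\int_K\omega\dd V^j\le C\,\fb(K').
\end{equation}
Let $f$ be smooth and compactly supported, with $\EL[f]=0$. Suppose that on the
wall $f=\lambda+A:\Pi S^\perp\Pi$ for all $S$, where the function $\lambda$ and
the matrix $A$ are smooth and independent of $S$. Then
\begin{equation}\label{eq:L}
\mathcal L(f)=\int A:\mathrm d\bB-\int\lambda\dd\fb .
\end{equation}
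\end{prop}
\begin{proof}
By \eqref{eq:Xweak} and Lemma~\ref{lem:neck}, the fields $\eps_j^{-1/2}u^j$ and
their spatial gradients are bounded in $L^2_{\rm loc}$. They tend to zero as
distributions by Proposition~\ref{prop:improve}. Away from the wall they solve
linear parabolic equations, so they tend to zero smoothly there. The gradient
bound shows that the integral of $u^2$ over the $\sigma$-neighborhood of the wall
is $O(\sigma\eps_j)$. Hence $\int u^2=o(\eps_j)$ locally. The first assertions
follow, and \eqref{eq:omega} follows from \eqref{eq:neck} as $\sigma\to0$.

Suppose first that $\EL[f]=0$ and that $f$ vanishes on the wall for all $S$. The
linear term in \eqref{eq:expand} is $o(\eps_j)$, because $\EL_j[f]\to0$ smoothly.
The Taylor remainder is at most
\[
C\dist(\cdot,\mathrm{wall})\,|\nabla u|^2+C|u|\bigl(|u|+|\nabla u|\bigr),
\]
and $f\to0$ uniformly on the support of $V^j-V_u$. Thus $\mathcal L(f)=0$.

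Now extend $\lambda$ and $A$ off the wall, and let $X=\lambda X_0$. The previous
case applies to $|S^\perp X|^2$, so $\int|S^\perp X|^2\dd V^j=o(\eps_j)$. By
\eqref{eq:p} and Cauchy--Schwarz, $\mathcal L(p_X)=0$. On a smooth hypersurface we
have $\int p_X=\int(W^\perp-\bH)\cdot X^\perp$. Both factors vanish on $\Gamma$,
so $\EL[p_X]=0$. By \eqref{eq:poho}, the previous case applies to
\[
f-p_X-(A-\lambda I):\Pi S^\perp\Pi .
\]
This proves \eqref{eq:L}.
\end{proof}

\subsection{The defect measure is a supersolution}
Let $\Gamma=\C$. We identify the wall with $\R^k\times\R$. For $L^2\ge4m$ put
$\alpha=16m/L^2$ and
\[
\psi_L(y,t):=|t|^{-m/2-\alpha}\,e^{-|y|^2/4|t|}
\Bigl(1-\frac{|y|^2}{L^2|t|}\Bigr)_+^4\qquad(t<0).
\]

\begin{lem}\label{lem:super}
Suppose $V^j\to V_\C$ over an open set $\Omega$ in the variables $(x_1,Y)$, and
that $\Omega$ is covered by cylinders on which $\fe^j=O(\eps_j)$. Then, along a
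subsequence, $\fb$ is defined in $\Omega$ and has the following properties.
\begin{enumerate}
\item[(i)] If $Q$ has radius $r$ and $\frac32Q\Subset\Omega$, then
\[
c\,r^{-m-2}\fb(\tfrac12Q)\le\liminf\frac{\fe^j(Q)}{\eps_j}
\le\limsup\frac{\fe^j(Q)}{\eps_j}\le Cr^{-m-2}\fb(\tfrac32Q).
\]
\item[(ii)] Let $\psi$ be a translate of $\psi_L$. The projection of $\psi\fb$ to
the time axis has a nondecreasing density on every interval over which the support
of $\psi$ lies in $\Omega$.
\item[(iii)] Suppose $Y'$ is later than $Y$ by at least $10$, and the
$5$-neighborhood of the segment $YY'$ in the wall lies in $\Omega$. Then
$\fb(Q_2(Y))\le C\fb(Q_1(Y'))$, with $C$ locally bounded in $Y'-Y$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:Xweak} and Proposition~\ref{prop:improve}, we can apply
Proposition~\ref{prop:defect} over any relatively compact subset of $\Omega$.

Let $\psi(Y)\ge0$ be a test function and let $Z(Y)$ be a vector field along the
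wall. Put $\phi=\psi\chi(|x|)$, where $\chi$ has small support and equals one near
zero. If $W^j\to0$ are velocity fields of $\Gamma^j$, so are $W^j+\Pi Z$. Hence
\eqref{eq:D2} gives
\[
\mathcal L(f_{\phi,Z})=\lim\eps_j^{-1}\D_{W^j+\Pi Z}(\phi)\ge0 .
\]
The function $f_{\phi,Z}$ is invariant under the reflections in $P_1$ and $P_2$,
so $\EL[f_{\phi,Z}]=0$. Put $U=2\psi Z-\nabla\psi$. On the wall,
\[
f_{\phi,Z}=\psi_t+\dv U+(\psi Z\otimes Z-\nabla U):\Pi S^\perp\Pi .
\]
By \eqref{eq:L},
\begin{equation}\label{eq:super}
\int(\psi_t+\dv U)\dd\fb+\int(\nabla U-\psi Z\otimes Z):\mathrm d\bB
=-\mathcal L(f_{\phi,Z})\le0 .
\end{equation}

With $Z=0$, this bounds $\lim\eps_j^{-1}\D_{W^j}(\phi)$ by
$C\fb(\operatorname{spt}\psi)$. Together with Propositions~\ref{prop:defect} and
\ref{prop:improve}, it gives the upper bound in (i). For the lower bound, compute
$\fb$ with almost optimal graphs $g^j$ on $Q$, and test $V^j-V_{g^j}$ with a
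cutoff times $b$.

For (ii), take $\psi=\eta(t)\psi_L$ with $\eta\ge0$, and
$Z=\nabla\psi/(\psi+\tau)$. As $\tau\downarrow0$, \eqref{eq:super} and dominated
convergence give
\[
\int\eta'\psi_L\dd\fb+\int\eta\,\psi_L\,q\dd\fb\le0,
\]
where, with $v=\log\psi_L$,
\[
q=v_t+\Delta v+|\nabla v|^2+\lambda_{\min}(\nabla^2v).
\]
At $t=-1$, write $a=|y|^2/L^2$ and $h=1-a$. Using $k+1=m$, we compute
\[
q=\alpha+\frac4h\Bigl(a-\frac{2m}{L^2}\Bigr)+\frac{32a}{L^2h^2}.
\]
If $a<2m/L^2$, then $h\ge1/2$ and the second term is at least $-\alpha$. So
$q\ge0$, at all times by scaling. This proves (ii).

Fix $L$ and place the vertex of $\psi_L$ at a point $Y_1$. If
$Y_1-Y_0=(y,4r^2)$ with $|y|\le r$, and $r$ is small, then (ii) gives
$\fb(Q_r(Y_0))\le C\fb(Q_r(Y_1))$. Each point of $Q_2(Y)$ is joined to $Y'$ by a
bounded number of such steps. This proves (iii).
\end{proof}

\subsection{Proof of the Harnack inequality}
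Lemma~\ref{lem:super} gives a Harnack inequality with a small multiple of the
excess on a larger set as an error. It applies only at scales where the excess is
small. We remove both restrictions by one induction.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
By the definition of $\fe$, with $p=m+22$,
\begin{equation}\label{eq:mono}
\fe(Q')\le C(r/r')^p\,\fe(Q'')\quad\text{if }Q'\subset Q''\text{ have radii }r'\le r.
\end{equation}
Choose $R\ge1$ with $Q\subset\{|y|<R/4,\ t>-R/2\}$, and put
$r_l=10^{-4}R^{-1}2^{-l}$. By Brakke's theorem the flow consists of two smooth
graphs over the relevant part of $\{|x_1|\ge1/4\}$. Define
\[
\fe(Y,r):=\sup_{|x_1|\le1}\fe\bigl(Q_r(x_1,Y)\bigr),\qquad \fe_*:=\fe(Q_2).
\]
For $1\le\lambda\le2$ put
\begin{gather*}
\Omega_\lambda:=\{t+|y|/R<\lambda,\ t>-R-\lambda\},\qquad
h_\lambda:=\min\bigl\{\lambda-t-|y|/R,\ \sqrt{R+\lambda+t}\bigr\},\\
\Omega_\lambda^l:=\{h_\lambda\ge100r_l\},\qquad
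a_l:=\sup_{Y\in\Omega^l_\lambda}\fe(Y,r_l).
\end{gather*}
For a small $\epsilon_0>0$, consider the statement
\[
\mathrm H(J,\lambda):\qquad\fe(Y,r_l)\le\epsilon_02^{-l}\quad\text{for all }
Y\in\Omega_\lambda,\ 0\le l\le J .
\]
For any given $J_0$, it holds with $(J,\lambda)=(J_0,2)$ if $\epsilon$ is small.

\emph{Step 1: flatness at all scales.}
Assume $\mathrm H(J,\lambda)$. Two competitors $g,g'$ on a unit cylinder satisfy
\[
\|g-g'\|_{C^1(Q_{1/2})}\le C\|V_g-V_{g'}\|^{1/2}
\]
when the right side is small. This follows by testing with $\omega$ and using
interior estimates. Apply it to almost optimal graphs on concentric cylinders of
radii $r_0,\dots,r_l$, starting from $\C$, and sum. On the half cylinder, the
graphs at level $l\le J$ have gradients within $C\epsilon_0^{1/2}$ of
$\nabla\ell_1$ and $\nabla\ell_2$.

\emph{Step 2: a three-term inequality.}
Let $l<J$. Suppose that, after scaling $r_l$ to one, $Y'-Y$ lies in a given
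compact subset of $\{t\ge10\}$. Suppose also that the $10r_l$-neighborhood
$\mathcal U$ of the segment $YY'$ lies in $\Omega_\lambda$. We claim that there is
$C_1$ such that, for every $\kappa>0$ and sufficiently small $\epsilon_0$,
\begin{equation}\label{eq:three}
\fe(Y,r_l)\le C_1\,\fe(Y',2r_l)+\kappa\sup_{\mathcal U}\fe(\cdot,r_l/2).
\end{equation}

Consider a sequence of counterexamples with $\epsilon_0\to0$, scaled so that
$r_l=1$. Let $\eps_j$ be the supremum on the right. It is positive, since
otherwise the left side vanishes. Translate to the origin a cylinder which almost
attains $\fe(Y,1)$. By Step~1, the flows over $\{|x_1|<9\}\times\mathcal U$
approach pairs of static hyperplanes parallel to $P_1$ and $P_2$. If these do not
meet over $\{|x_1|\le2\}$, the left side vanishes by Brakke's theorem. Otherwise a
subsequence converges, after vertical translation, to a translate of $\C$. Then
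Lemma~\ref{lem:super}(i) and (iii) give
$\fe(Y,1)\le C\fe(Y',2)+o(\eps_j)$, with $C$ independent of $\kappa$. This proves
\eqref{eq:three}.

\emph{Step 3: a recurrence.}
Let $Y=(y,t)\in\Omega^l_\lambda$ and $r=r_l$. On $\{|y|\le1,\ 0\le t\le2\}$,
\eqref{eq:mono} bounds $\fe(\cdot,r)$ and $\fe(\cdot,2r)$ by $C2^{pl}\fe_*$. If
$Y$ is not in this set, we choose $Y'$ as follows.
\begin{itemize}
\item If $l=0$, let $Y'=(0,\lambda-90r)$, which is in that set.
\item If $l\ge1$ and $|y|\ge200Rr$, let $Y'=(y-200Rr\,y/|y|,\ t+(200r)^2)$.
\item If $l\ge1$ and $|y|<200Rr$, then $t<0$, and we let $Y'=(y,\ t+(200r)^2)$.
\end{itemize}
In the last two cases $Y'\in\Omega_\lambda^{l-1}$. Since $h_\lambda$ is concave,
$\mathcal U\subset\Omega_\lambda^{l+1}$ in all cases. With $a_{-1}=0$, we obtain
\[
a_l\le C_1a_{l-1}+C2^{pl}\fe_*+\kappa a_{l+1}\quad(0\le l<J),\qquad a_J\le1 .
\]
Put $A=\max\{4C_1,2^p\}$, $M=2^{p+2}A$ and $\kappa=\frac14M^{-2}$. This fixes
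$\epsilon_0$. For large $C$, the right side of
\begin{equation}\label{eq:al}
a_l\le CA^l\fe_*+M^{-2(J-l)}
\end{equation}
is a supersolution of the recurrence. The difference of the two sides, divided by
$A^l$, cannot have a positive maximum, because $C_1/A+\kappa A<1$. So
\eqref{eq:al} holds.

\emph{Step 4: induction on $J$.}
Suppose $\fe_*\le M^{-J}$, and take $l=\lfloor J/2\rfloor$. By \eqref{eq:mono} and
\eqref{eq:al},
\[
\fe(Y,r_{J+1})\le C2^{pJ}\bigl(A^J\fe_*+M^{-J}\bigr)\le C4^{-J}\le\epsilon_02^{-J-1}
\qquad(Y\in\Omega^l_\lambda),
\]
provided $J\ge J_0$ and $J_0$ is large. Hence $\mathrm H(J+1,\lambda-100r_l)$
holds. The total decrease of $\lambda$ over all $J$ is less than one.

If $\fe_*=0$, the induction never stops, and \eqref{eq:al} gives $\fe(Y,r_0)=0$ on
$\Omega^0_1$. Otherwise we reach some $J$ with $\fe_*>M^{-J}$, and \eqref{eq:al}
gives $\fe(Y,r_0)\le C\fe_*$ on $\Omega_1^0$. In both cases \eqref{eq:Xweak} and
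Proposition~\ref{prop:improve} give $\fe(Q)\le C\fe_*$.
\end{proof}

\section{Uniqueness, regularity and rigidity}\label{sec:main}
Take $(z_0,T)=(0,0)$. Let $N_s$ be the slice at time $t=-e^{-s}$, dilated by
$e^{s/2}$. With $\rho=(4\pi)^{-m/2}e^{-|z|^2/4}$ and $\Phi=\bH+z^\perp/2$, put
\[
F(N)=\int_N\rho,\qquad G(N)^2=\int_N|\Phi|^2\rho,\qquad E(s)=F(N_s)-F(\Sigma).
\]
The drop of $E$ on an interval bounds $\int G^2\dd s$, and locally it bounds the
measure $\mathcal M$. Let $\mathbf d(N,N')$ be the supremum of
$|\int_N\varphi\rho-\int_{N'}\varphi\rho|$ over $|\varphi|+|\nabla\varphi|\le1$.
Under \eqref{eq:area} it metrizes weak convergence. For $|\varphi|\le1$, Brakke's
inequality applied to $(1\pm\varphi)\rho$ gives
\begin{equation}\label{eq:transport}
\Bigl|\int_{N_{s_2}}\varphi\rho-\int_{N_{s_1}}\varphi\rho\Bigr|
\le\int_{s_1}^{s_2}\!\!\int_{N_s}|\nabla\varphi||\Phi|\rho+E(s_1)-E(s_2).
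\end{equation}
In particular $\mathbf d(N_{s_1},N_{s_2})\le C(E(s_1)-E(s_2))^{1/2}$ on intervals
of bounded length.

When a rescaled flow is close to $\C$ on a large compact set, we discard its part
outside a large slab $\{|x_2|<R\}$ before computing $\fe$. By clearing out, the
rest is a flow over the cylinders considered.

\subsection{Two hyperplanes}
Here $F(\C)=2$. Let $\C'$ be a pair of hyperplanes through the origin close to
$\C$, and use coordinates $(x,y)\in\R^2\times\R^k$ in which its wall is
$\{x=0\}$. Put
\[
d=\dist(\cdot,\C'),\qquad\bar d^{\,2}=\frac{d^2}{1+d^2},\qquad
D^2=\int_N\bar d^{\,2}\rho,\qquad\hat r=\min\{|x|,1\}.
\]
Let $\tau=|S\nabla d_i|$ on the thin wedge $\{|d_i|<c|x|\}$, for $i=1,2$, and
$\tau=1$ elsewhere. Then $b\le\tau^2$ and $|S^\perp x|\le|x|\tau+d$.

\begin{lem}\label{lem:gauss}
Let $N$ be an integral varifold satisfying \eqref{eq:area}, with $G<\infty$ and
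$F(N)\ge2$. Suppose it is a small $C^1$ graph over $\C'$ in
$\{1/2<|x|<3,\ |y|<3\}$. Then, for $R\ge2$,
\[
F(N)-2+\int_N(b+\hat r^2\tau^2)\rho+R^2\int_{N\setminus B_R}\bar d^{\,2}\rho
\le C(D^2+G^2).
\]
\end{lem}
\begin{proof}
We use the identity $\int(\dv_SX-\frac12z\cdot X)\rho=-\int\Phi\cdot X\rho$. With
$X=\varphi^2z$ it gives
\begin{equation}\label{eq:moment}
\int|z|^2\varphi^2\rho\le C\int\bigl(\varphi^2+|S\nabla\varphi|^2+\varphi^2|\Phi|^2\bigr)\rho .
\end{equation}
Take $\varphi=\bar d^{\,2}$. Since $d^2\le2\bar d^{\,2}+|z|^2\bar d^{\,4}$, we get
$\int d^2\rho\le C(D^2+G^2)$. Next take $X=\zeta^2d_i\nabla d_i$, where $\zeta$ is
Lipschitz, equals $\hat r$ on the $i$th wedge, and is supported in a slightly
wider wedge. Outside the wedges $\hat r\le Cd$. We obtain
\begin{equation}\label{eq:tilt}
\int(\hat r^2\tau^2+d^2)\rho\le C(D^2+G^2).
\end{equation}

Let $\zeta_0$ increase smoothly from $0$ to $1$ on $[1,2]$, and put
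\[
f_l(r)=r^{-l}e^{r^2/4}\Bigl(\int_0^rs^{l-1}e^{-s^2/4}\dd s
-\zeta_0(r)\int_0^\infty s^{l-1}e^{-s^2/4}\dd s\Bigr).
\]
Then $lf_l+rf_l'-\frac12r^2f_l=1-w_l$, with $w_l$ supported in $[1,2]$. Moreover
$|f_l|\le C(1+r^2)^{-1}$, $|f_l'|\le Cr(1+r^2)^{-2}$, and $f_1\ge1$ on $[0,1]$.
Let
\[
X=f_1(|x|)\,x+w_1(|x|)f_k(|y|)\,y .
\]
Using $\dv_Sx=1+b$, $\dv_Sy=k-b$ and $Sx\cdot y=-S^\perp x\cdot S^\perp y$, we find
\[
\dv_SX-\tfrac12z\cdot X\ge1-w_1w_k+b-C(\hat r^2\tau^2+d^2),\qquad
|S^\perp X|^2\le C(\hat r^2\tau^2+d^2).
\]
Hence $F(N)+\int b\rho\le\int w_1w_k\rho+C(D^2+G^2)$. The function $w_1w_k\rho$ is
supported in the graphical region, is even under reflection in either hyperplane,
and has integral $2$ over $\C'$. By \eqref{eq:tilt}, its integral over $N$ is
$2+O(D^2+G^2)$. This bounds the first two terms of the lemma.

For the tail, apply \eqref{eq:moment} to $\varphi=\hat r\bar d$. Also take
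$X=\bar d^{\,2}y$ and use $|S\nabla\bar d\cdot y|\le|y|\sqrt b$. This gives
$\int|y|^2\bar d^{\,2}\rho\le C\int(\bar d^{\,2}+b+|\Phi|^2)\rho$. The two bounds
together prove the tail estimate.
\end{proof}

Write $\fe(r)$ for the neck excess on the cylinder of radius $r/2$ centered at
$(x_1,y,t)=(0,0,-r^2)$.

\begin{lem}\label{lem:decay}
Suppose that $E\ge0$ and that $N_s$ is sufficiently close to $\C$ for $|s|\le2$.
Put $\Delta^2=E(-2)-E(2)$. Then $E(-2)+\fe(1)\le C\Delta^2$.
\end{lem}
\begin{proof}
Consider a sequence of such flows converging to $\C$. Choose pairs $\C_j$
minimizing $D_j^2=\int_{-1}^1D^2\dd s$ in a small closed neighborhood of $\C$.
Then $\C_j\to\C$. By \eqref{eq:transport} with $\varphi=\bar d^{\,2}$, we have
$D\le C(D_j+\Delta_j)$ on $[-2,2]$.

By Brakke's theorem, Lemma~\ref{lem:gauss} applies on compact subintervals of
$(-2,2)$. It bounds the local integrals of $b$ and of
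$|\bH|^2=|\Phi-z^\perp/2|^2$, and that of $\omega$ away from the wall, by
$C(D_j^2+\Delta_j^2)$. The last sentence of Lemma~\ref{lem:neck} and Poincar\'e's
inequality now give
\begin{equation}\label{eq:Xflat}
\X(\C_j;K)\le C_K(D_j^2+\Delta_j^2)
\end{equation}
on compact sets. By Lemma~\ref{lem:gauss} and Proposition~\ref{prop:improve}, it
remains to prove $D_j\le C\Delta_j$.

Suppose $\Delta_j/D_j\to0$. A subsequence of $u^j/D_j$ converges to a function
$u$, smoothly away from the wall, and in $L^2_{\rm loc}$ by the gradient bound. By
\eqref{eq:Xflat} and \eqref{eq:weak}, $u$ solves the heat equation on each whole
hyperplane. It is self-similar, because $\int G^2\dd s=o(D_j^2)$. Its profile is
therefore a solution in $L^2(\rho)$ of
$\Delta u-\frac12z\cdot\nabla u+\frac12u=0$, so it is linear.

The graph of $D_ju$ over $\C_j$ is then a pair of hyperplanes $\C_j'$. On compact
sets, the integral of the squared distance to $\C'_j$ is $o(D_j^2)$. Here the
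non-graphical part is negligible, since it has mass $O(D_j^2)$ and lies at
distance $o(1)$. The distances to $\C_j$ and $\C_j'$ differ by at most $CD_j|z|$,
so the tail estimate extends this to the Gaussian integral over $|s|\le1$. This
contradicts the choice of $\C_j$.
\end{proof}

\begin{prop}\label{prop:flat}
There is $r_1>0$ such that, for every small $\eta>0$, the following holds for some
$\epsilon>0$. Suppose a flow in $\R^{m+1}\times[-1,0)$ has Gaussian density at
least two at the origin, and $\mathbf d(N_0,\C)<\epsilon$. Then $N_s$ converges as
$s\to\infty$, $\mathbf d(N_s,\C)<\eta$ for all $s\ge0$, and $\fe(r)=0$ for all
$r\le r_1$.
\end{prop}
\begin{proof}
As long as $\mathbf d(N_s,\C)<\eta$, Lemma~\ref{lem:decay} gives
$E(s+4)\le(1-c)E(s)$. Summing \eqref{eq:transport}, we get
$\mathbf d(N_s,\C)\le C\epsilon^{1/2}$. So for small $\epsilon$ the flow never
leaves the $\eta$-neighborhood, and it converges. Moreover
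\begin{equation}\label{eq:upper}
\fe(r)\le Cr^\gamma
\end{equation}
for some $\gamma>0$ depending only on $\C$ and $\Lambda$.

Fix $L\ge4$ with $L^2\ge4m$ and $3\alpha<\gamma$. We claim that there is
$\vartheta\in(0,1/4)$ such that, for small $\eta$ and $r_1$,
\begin{equation}\label{eq:lower}
\fe(r)\le\vartheta^{-3\alpha}\,\fe(\vartheta r)\qquad(r\le r_1).
\end{equation}
It suffices to consider $r=1$ and a sequence of flows converging to $\C$ on
$\{t<0\}$. Put $\eps_j=\fe^j(\vartheta)$. By Theorem~\ref{thm:harnack}, the excess
is $O(\eps_j)$ on each cylinder in $\{t<-\vartheta^2\}$. So we may assume
$\eps_j>0$ and apply Lemma~\ref{lem:super}.

Theorem~\ref{thm:harnack} at scale $\vartheta$ and Lemma~\ref{lem:super}(i) give
\[
\fb\bigl(B_{2L\vartheta}\times(-4\vartheta^2,-2\vartheta^2)\bigr)\le C_L\vartheta^{m+2},
\]
with $C_L$ independent of $\vartheta$. Hence the density in
Lemma~\ref{lem:super}(ii) is at most $C_L\vartheta^{-2\alpha}$ for
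$t\le-4\vartheta^2$. By (i) again,
$\limsup\fe^j(1)/\eps_j\le C_L\vartheta^{-2\alpha}$. This proves \eqref{eq:lower}
for small $\vartheta$.

Iterating \eqref{eq:lower} and using \eqref{eq:upper}, we get
$\fe(r)\le C\vartheta^{(\gamma-3\alpha)n}$ for every $n$. Thus $\fe(r)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(F)}]
After rescaling, Proposition~\ref{prop:flat} applies. So $N_s$ converges, and the
limit must be $\C$. This proves uniqueness.

Rescale further. Then the proposition applies at every point $Z$ of density at
least two in a fixed backward neighborhood of the origin. By monotonicity, all
such points lie as close to $\{x=0\}$ as we wish. Let $Z$ lie over $(y,t)$. The
proposition shows that, over each nearby $(y',t')$ with
$|y'-y|<\frac12\sqrt{t-t'}$, there is a point near which the flow consists of two
smooth crossing sheets. Such a point again has density two. Starting from the
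origin and taking many small steps, we find such a point $Z(Y)$ over every
$Y=(y,t)$ near the origin with $t<0$.

Let $Z'\ne Z(Y)$ be another nearby point of the flow over $Y$, at distance $r$
from $Z(Y)$. At scale $r$ about $Z(Y)$, the flow at earlier times is close to
$\C$. So the Gaussian ratios near $Z'$ at scale $cr$ are close to one. By
unit-regularity and White's local regularity theorem \cite{WhiteReg}, $Z'$ is a
regular point whose tangent plane is close to $P_1$ or $P_2$.

Thus the flow is smooth and properly immersed in a backward neighborhood of the
origin, with all tangent planes close to $P_1$ or $P_2$. It is therefore a sum of
graphs with small gradient. Since it is close to $\C$, there is exactly one over
each $P_i$. Interior estimates for graphical flows extend both smoothly to $t=0$.
\end{proof}

\subsection{Closed shrinkers}
Let $\Sigma$ be of type (C). At a late time of the given blowup sequence, a wide
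annulus surrounding $\Sigma$ misses the support of the rescaled flow. By
comparison with spheres, the middle sphere of this annulus, in the original
coordinates, misses the flow up to time zero. We discard the part outside it. By
comparison with spheres and clearing out, $N_s$ is then supported near $\Sigma$ for
as long as $\mathbf d(N_s,\Sigma)$ stays small.

Simon's inequality \cite[Theorem~3]{Simon} applies to $F$ on the normal bundle of
the immersion, as in \cite{Schulze}. It gives $0<\gamma\le1$ such that
\begin{equation}\label{eq:loj}
|F(\Sigma')-F(\Sigma)|\le C\,G(\Sigma')^{1+\gamma}
\end{equation}
for all normal graphs $\Sigma'$ that are small in $C^3$.

For an integer $n$, rescale so that $s=n$ corresponds to $t=-1$. Let $\fe_n$ be
the infimum of $\|V-V_{\Gamma'}\|$ on $\{|s-n|<1\}$ over models $\Gamma'$ in a
fixed small $C^3$ neighborhood of $\Gamma=\sqrt{-t}\,\Sigma$. Put
\[
\Delta_n^2:=E(n-5)-E(n+5).
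\]
Fix a nonnegative $\eta\in C_c^\infty(-3,3)$, positive on $[-2,2]$, with integral
one.

\begin{lem}\label{lem:closed}
There is $C$ such that, for every $\kappa>0$, the following holds whenever $N_s$
is sufficiently close to $\Sigma$ for $|s-n|\le20$. There are numbers $\beta_n$
with $|\beta_n|\le C\fe_{n+10}$ and
\begin{align}
\fe_n&\le C\beta_n+\kappa\,\fe_{n+10},\label{eq:c1}\\
E(n+5)+\beta_n&\le C(\Delta_n+\fe_{n+10})^{1+\gamma},\label{eq:c2}\\
\beta_n-\beta_{n+1}&\le C(\Delta_n+\fe_{n+10}+\fe_{n+11})(\fe_{n+10}+\fe_{n+11}).
\label{eq:c3}
\end{align}
\end{lem}
\begin{proof}
At a small scale about a point of its wall, $\Gamma$ is close to a static pair of
hyperplanes. So Theorem~\ref{thm:harnack} bounds the distance from $V$ to a model
near that point by the same distance on a strictly later cylinder. The wall of
$\Sigma$ is compact. A bounded number of such steps, combined with
Proposition~\ref{prop:improve}, therefore gives a model $\Gamma^n$ on
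$\{|s-n|<5\}$ with
\begin{equation}\label{eq:Gn}
\|V-V_{\Gamma^n}\|\le C\fe_{n+10}.
\end{equation}
Let $\Gamma^n_s$ be its rescaled slices, and define the area deficit
\[
\beta_n:=\int\eta(s-n)\bigl(F(\Gamma^n_s)-F(N_s)\bigr)\dd s .
\]

Let $\rho_0$ be the backward heat kernel at the origin. The field $W=z/2t$ is a
velocity field of $\Gamma$. For every function $\theta(t)$, Huisken's identity and
\eqref{eq:shrinker} read
\begin{equation}\label{eq:huisken}
f_{\theta\rho_0,W}=\theta'\rho_0,\qquad\EL[\theta\rho_0]=0 .
\end{equation}

To prove \eqref{eq:c1}, take a sequence of flows converging to $\Gamma$ and put
$\eps_j=\fe_{n+10}$, which we may assume positive. By \eqref{eq:L},
$\mathcal L(\theta\rho_0)=-\int\theta\rho_0\dd\fb$. Hence
\[
\lim\beta_n/\eps_j\ge c\,\fb(\{|s-n|\le2\}).
\]
By \eqref{eq:D2} and \eqref{eq:huisken}, the same formula bounds
$\limsup\eps_j^{-1}\D_{W^j}(\{|s-n|\le3/2\})$ by $C\fb(\{|s-n|\le2\})$. Then
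\eqref{eq:omega} and Proposition~\ref{prop:improve} give
$\limsup\fe_n/\eps_j\le C\fb(\{|s-n|\le2\})$. This proves \eqref{eq:c1}.

For a smooth field $X$, the integral $\iint\Phi\cdot X\rho$ is the integral of a
smooth function of $(z,S,t)$. By \eqref{eq:Gn}, the shrinker quantity of
$\Gamma^n$ is therefore $O(\Delta_n+\fe_{n+10})$ as a distribution. It solves the
linearized rescaled equation. By interior estimates it is $O(g)$ in every $C^l$ on
$\{|s-n|\le4\}$, where
\[
g:=\Delta_n+\fe_{n+10}.
\]
Now \eqref{eq:c2} follows by integrating \eqref{eq:loj} for $\Gamma^n_s$ against
$\eta(s-n)$.

It also follows that $\Gamma^n$ has a velocity field $W^n=z/2t+O(g)$ in $C^{11}$.
Take $\theta=\int_{s-n-1}^{s-n}\eta\ge0$. By \eqref{eq:D2}, \eqref{eq:huisken} and
\eqref{eq:Gn},
\[
0\le(V-V_{\Gamma^n})(f_{\theta\rho_0,W^n})
\le(V-V_{\Gamma^n})(\theta'\rho_0)+Cg\,\fe_{n+10}.
\]
The first term on the right is $\beta_{n+1}-\beta_n$, except that $\Gamma^{n+1}$
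is replaced by $\Gamma^n$. By Proposition~\ref{prop:improve}, these two models
differ by $O(\fe_{n+10}+\fe_{n+11})$ in $C^2$. By Taylor's formula, their Gaussian
areas differ by at most the right side of \eqref{eq:c3}. This proves
\eqref{eq:c3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(C)}]
We have $E\ge0$ and $E\to0$. By \eqref{eq:c1} and \eqref{eq:c2} with $\kappa$
small, there is $\epsilon>0$ such that
\begin{equation}\label{eq:onesided}
E(n+5)+\fe_n\le C\Delta_n^{1+\gamma}+2^{-30}\fe_{n+10}
\end{equation}
whenever $\mathbf d(N_s,\Sigma)<2\epsilon$ for $|s-n|\le20$.

\emph{Finite length.}
Suppose this closeness holds for $n_0\le n\le n_1$, where $n_1\le\infty$. Put
\[
\Delta_n^*:=\max\Bigl\{2^{n-n_1},\ \max_{n\le i\le n_1}2^{n-i}\Delta_i\Bigr\}.
\]
Iterating \eqref{eq:onesided} gives
\begin{equation}\label{eq:star}
E(n+5)+\fe_n\le C(\Delta_n^*)^{1+\gamma}.
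\end{equation}
Call $i$ \emph{dominant} if $\Delta_i^*=\Delta_i$. For such $i$ we have
$E(i-5)\le C\Delta_i^{1+\gamma}$. With $\nu=\gamma/(1+\gamma)$, concavity gives
\[
\Delta_i\le C\bigl(E(i-5)^\nu-E(i+5)^\nu\bigr).
\]
Each $\Delta_n^*$ equals either $2^{n-n_1}$, or $2^{n-i}\Delta_i$ for a dominant
$i\ge n$. Hence, for every $l\ge0$,
\begin{equation}\label{eq:length}
\sum_{n_0\le n\le n_1-l}\Delta_n^*\le CE(n_0-5)^\nu+2^{1-l}.
\end{equation}

Fix $l$ large, and then take $n_0$ far along the given blowup sequence. Suppose
that $\mathbf d(N_s,\Sigma)$ first reaches $\epsilon$ at a time $s_*>n_0$. Since
$E$ is small, \eqref{eq:transport} keeps it below $2\epsilon$ until time
$s_*+l+22$. So \eqref{eq:length} applies with $n_1-l\ge s_*$. Together with
\eqref{eq:transport}, it gives $\mathbf d(N_s,\Sigma)<\epsilon/2$ near $s_*$, a
contradiction. Thus we may take $n_1=\infty$, and
\begin{equation}\label{eq:summable}
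\sum_{n\ge n_0}(\Delta_n+\fe_n)<\infty
\end{equation}
by \eqref{eq:star} and \eqref{eq:length}. In particular $N_s\to\Sigma$.

\emph{Vanishing of the necks.}
Put $\bar\fe_n=\sup_{i\ge n}\fe_i$. Since $\beta_i\to0$, summing \eqref{eq:c3}
gives
\[
\beta_i\le C\,\bar\fe_n\sum_{i'\ge n}(\Delta_{i'}+\fe_{i'})\qquad(i\ge n).
\]
By \eqref{eq:c1} and \eqref{eq:summable}, we get $\bar\fe_n\le\frac12\bar\fe_n$
for large $n$. Hence $\fe_i=0$ for all large $i$. The rescaled flow is then a
smooth normal graph over $\Sigma$, and it converges smoothly by interior
estimates.
\end{proof}

\subsection{Rigidity among embedded self-shrinkers}
\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Suppose that a shrinker far along the sequence has Gaussian area at least
$F(\Sigma)$, and consider its self-similar flow. In case (F),
Proposition~\ref{prop:flat} shows that it has double points. In case (C), it lies
near $\Sigma$ because it is connected. Then \eqref{eq:onesided} applies, with
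$\Delta_n=0$ and $\fe_n$ independent of $n$. So $\fe_n=0$, and again there are
double points. This contradicts embeddedness.
\end{proof}

\section{Examples}\label{sec:examples}
\paragraph{Shrinkers of type (C).}
In every dimension, the union of the round sphere and Angenent's shrinker
$S^1\times S^{m-1}$ \cite{Angenent} is of type (C). The two hypersurfaces meet by
the avoidance principle. Their profile curves are distinct geodesics of one metric
on the half-plane, so they meet transversally. For the same reason, each closed
immersed rotational shrinker of Drugan--Kleene \cite{DK} is of type (C) if its
profile has no triple point. None of these is a tangent flow of a smooth embedded
flow, unless it is itself embedded.

\paragraph{The role of the hypotheses.}
Small dilates of Scherk's surface, times $\R^{m-2}$, show that closeness to $\C$
does not imply the conclusion of Proposition~\ref{prop:flat} without the density
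assumption. A flow which equals $\C$ until some time and then resolves the
crossing shows that the order of times in Theorem~\ref{thm:harnack} cannot be
reversed.

The cyclic condition is used only in Step~2 of Lemma~\ref{lem:neck}, and it cannot
be dropped. When an edge between two triple junctions of a planar network
collapses, the tangent flow can be a pair of lines meeting at $60^\circ$
\cite{MNP}. The product of such a flow with $\R^{m-1}$ is not immersed near the
singular point.

\end{document}
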